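\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{rmq}{Remark}

\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Leb}{Leb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\mm}{\mathbf{m}}
\newcommand{\dd}{\,\mathrm{d}}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}

\title{Decay of correlations for a quadratic map\\ driven by a quadratic map}
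\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a Jakobson theorem for the planar maps
$(y,x)\mapsto(b-y^2,\,a-x^2+\epsilon\psi(y))$, where $\psi$ is any nonconstant
polynomial. For almost every nonhyperbolic $b$, and for all nonhyperbolic $a$
outside a set whose measure tends to $0$ with $\epsilon$, almost every orbit
has two positive Lyapunov exponents and is described by an absolutely
continuous invariant measure. No domination of the fibers by the base is
assumed. Near nonrenormalizable parameters the measure is unique, and its
correlations are $O(n^{-\gamma})$ with $\gamma\to\infty$ as $\epsilon\to0$.
\end{abstract}

\section{Results}

\subsection{Coupled quadratic maps}

Once a map is known to be nonuniformly expanding, its statistical behavior is
well understood. It has absolutely continuous invariant measures \cite{ABV},
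and their rate of mixing is governed by the time that typical points need to
see the expansion \cite{ALP,Gou}. It is much less clear which maps have this
property. In dimension one they are abundant, by Jakobson's theorem
\cite{Jak}. In dimension two, the first test is to take two chaotic quadratic
maps and couple them weakly. We treat the case where one of them drives the
other.

Write $Q_c(z)=c-z^2$. Let $\mathcal R$ be the set of $c\in(1,2)$ for which
there is $C>1$ with
\begin{equation}\label{CE}
|(Q_c^n)'(c)|\geq C^{-1}e^{n/C}\quad\text{and}\quad
|Q_c^n(0)|\geq C^{-1}n^{-C}\qquad(n\geq1).
\end{equation}
This set has positive measure, and it contains almost every $c\in(1,2)$ for
which $Q_c$ has no attracting cycle \cite{Lyu,AM}.

Fix $b,a_*\in\mathcal R$ and a nonconstant real polynomial $\psi$. Set $g=Q_b$,
$Q=Q_{a_*}$, $Y=[-b,b]$ and $X=[-\beta,\beta]$, where
$\beta^2-\beta<a_*<\beta$. For small $\epsilon>0$ and $|a-a_*|\leq\epsilon$,
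the map
\begin{equation}\label{F}
F(y,x)=\bigl(b-y^2,\ a-x^2+\epsilon\psi(y)\bigr)
\end{equation}
sends $Y\times X$ into itself. The \emph{basin} of a measure is the set of
points whose orbits equidistribute with respect to it.

\begin{thm}\label{main}
Let $\gamma>0$. For small $\epsilon>0$ there is an open set
$G_\epsilon\subset(a_*-\epsilon,a_*+\epsilon)$, with
$\Leb(G_\epsilon)/2\epsilon\to1$ as $\epsilon\to0$, such that the following
holds for $a\in G_\epsilon$.
\begin{enumerate}
\item $F$ has finitely many ergodic absolutely continuous invariant
probability measures on $Y\times X$. Their basins cover Lebesgue almost every
point, and each of them has two positive Lyapunov exponents.
\item If $g$ and $Q$ are not renormalizable, there is only one such measure
$\mu$. For $\phi$ H\"older and $\chi$ bounded,
\[
\int\phi\cdot\chi\circ F^n\dd\mu-\int\phi\dd\mu\int\chi\dd\mu=O(n^{-\gamma}).
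\]
\end{enumerate}
\end{thm}

There is no relation between $a_*$ and $b$. The two maps may be equal, and the
driven map may be far more expanding than the driving one. Letting $a_*$
vary, we find that the stochastic behavior of the uncoupled system survives
for almost all parameters in the limit of small coupling.

\begin{cor}\label{global}
Fix $b\in\mathcal R$ and $\psi$. There are open sets $G'_\epsilon\subset\R$ with
$\Leb(\mathcal R\setminus G'_\epsilon)\to0$ such that, for $a\in G'_\epsilon$,
almost every point of $[-b,b]\times[-a,a]$ lies in the basin of an ergodic
absolutely continuous invariant measure of $F$ with two positive exponents.
\end{cor}

\begin{proof}
Let $G'_\epsilon$ be the interior of the set of such $a$. For each
$a_*\in\mathcal R$, the proportion of $(a_*-\epsilon,a_*+\epsilon)$ outside
$G'_\epsilon$ tends to $0$. Integrating over $a_*\in\mathcal R$ and exchanging
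the integrals gives
\[
\int_{\R\setminus G'_\epsilon}
\frac{\Leb(\mathcal R\cap(a-\epsilon,a+\epsilon))}{2\epsilon}\dd a\to0 .
\]
The integrand converges to $1_{\mathcal R}$ in $L^1(\R)$.
\end{proof}

\subsection{The Alves--Viana map and domination}

The map \eqref{F} is a relative of the skew product
$(\theta,x)\mapsto(d\theta,\,a_*+\epsilon\sin2\pi\theta-x^2)$. Viana \cite{Via}
proved that the latter has two positive exponents when $d\geq16$ and the
critical point of $Q$ is preperiodic. Alves \cite{Alv} constructed its
invariant measure, and Gou\"ezel \cite{Gou} bounded its correlations by
$O(e^{-c\sqrt n})$.

Much work has gone into relaxing the assumptions. Buzzi, Sester and Tsujii
\cite{BST} reached $d=2$, Schnellmann \cite{Sch1} treated
$\beta$-transformations, and Huang and Shen \cite{HS} allowed any nonconstant
analytic coupling. The results closest to ours have a base built from a
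quadratic map. This map is of Misiurewicz--Thurston type in the work of
Schnellmann \cite{Sch2} and of Gao and Shen \cite{GS}, and of
Benedicks--Carleson type in the work of Gao \cite{Gao}. As far as we know, all
these results keep a preperiodic critical point in the fiber and require the
base to expand more than the fibers. For a quadratic base, this is arranged by
replacing it with a high iterate. Ara\'ujo and Solano \cite{AS} construct
invariant measures without domination, but they assume that the fiber exponent
is positive.

Domination keeps the images of horizontal curves almost horizontal. They then
form a compact family, in which one can bound the order of tangency with the
critical line $\{x=0\}$. For \eqref{F} there is no such family. A curve can
become arbitrarily steep, be folded many times, and come back almost
horizontal.

\subsection{A condition in finite time}

For $y\in Y$, write
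\[
y_n=g^n(y),\qquad a_n=a+\epsilon\psi(y_n),\qquad f_n=Q_{a_n},\qquad
f_{s,t}=f_{t-1}\circ\dots\circ f_s .
\]
Let $P$ be the absolutely continuous invariant probability measure of $g$, and
set
\[
L=(\log1/\epsilon)^{1/6}.
\]
In contrast with dimension one, a single exclusion of parameters is enough.

\begin{thm}\label{criterion}
There is $A>3$, depending on $b$ and $a_*$, with the following property. Let
$\gamma>0$, let $\epsilon$ be small enough and let $|a-a_*|\leq\epsilon$. If
\begin{equation}\label{H}
P\bigl\{y:\ |f_{0,n}(0)|\leq2e^{-L}\text{ for some }1\leq n\leq L^A\bigr\}
<e^{-L/8},
\end{equation}
then both conclusions of Theorem~\ref{main} hold.
\end{thm}

We show in Proposition~\ref{selection} that \eqref{H} holds on an open set of
relative measure tending to $1$. Theorem~\ref{main} follows.

\begin{rmq}
We do not treat coupling in both directions, and we do not know whether the
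exclusion \eqref{H} is necessary. Our rate of mixing is weaker than the one in
\cite{Gou}, and we do not claim that it is optimal.
\end{rmq}

\subsection{Strategy of proof}

We study the degree of $f_{s,t}$ on the pullbacks of a small complex disk. The
main estimate, Theorem~\ref{degree}, says that with high probability all these
degrees are at most a small power of $t-s$. It rests on two implications.

First, a pullback of large degree meets the critical point many times. This
forces many close returns of the critical point to itself, on disjoint
intervals of time (paragraph~\ref{sec:folds}).

Second, a close return comes either from an unlikely \emph{accident} or from a
pullback of large degree on a much shorter interval
(paragraph~\ref{sec:returns}). Accidents are the events that Cartan's estimate
controls. If there is no accident, the image of the critical line is extremely
flat. If moreover the degrees are small, this flatness propagates into the
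complex domain, until it contradicts the fact that a square has no simple
zero. This step replaces domination.

Used alternately, the two implications reduce everything to families of
accidents on disjoint intervals, and these are almost independent. In
Section~\ref{sec:measures}, the bound on degrees yields regularity of the
densities in the fibers, and then the theorems.

Several tools are borrowed. Deducing shrinking from bounded degree by adding
moduli is due to Przytycki and Rohde \cite{PR}. The parameter estimate is the
first step of the scheme of \cite{BC,Tsu}. Analytic continuation was used to
exclude flat curves in \cite{BST,HS}, and Cartan's estimate plays a similar
role for cocycles in \cite{GoS}. The summation over families of intervals is a
Peierls argument, close in spirit to the combinatorics of \cite{Gou}. The
final coupling follows \cite{You99}.

\section{Pullbacks}

The letters $C$ and $c$ denote positive constants that do not depend on
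$\epsilon$, $a$ or $y$. We always assume that $\epsilon$ is small enough and
that $|a-a_*|\leq\epsilon$. We use freely Koebe's theorems, Hadamard's three
circles theorem and the standard facts on moduli and harmonic measure
\cite{Ahl}.

\subsection{Known facts}

\begin{enumerate}
\item[(K1)] The filled Julia sets $\cJ_Q\supset X$ and $\cJ_g\supset Y$ have
empty interior. There are $\delta\in(0,1/10]$ and $\lambda\in(0,1]$ such that,
for $w\in\cJ_Q$, each component of $Q^{-n}(B(w,3\delta))$ has diameter at most
$Ce^{-\lambda n}$. The same holds for $g$ \cite{GrS,PRS}.
\item[(K2)] $\sum_{j\geq0}1/(Q^j)'(a_*)\neq0$ \cite{Lev}.
\item[(K3)] $P$ is ergodic, has a positive exponent and has a density in
$L^{3/2}$. It is equivalent to Lebesgue measure on a cycle of intervals, which
almost every point of $Y$ enters \cite{NvS,dMvS}.
\item[(K4)] $(g,P)$ is modeled by a Young tower with exponential tails
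\cite{You98,BLS}. The transfer operator $\widehat\cL$ of the tower acts on a
space of weighted Lipschitz functions containing the constants, and
\[
\|\widehat\cL^nh\|\leq Ce^{-cn}\|h\|+C\|h\|_{L^1}
\]
(see \cite{You98,CG}). The weight can be chosen square integrable. Then, for
$\phi$ Lipschitz on $Y$, we have
$\|\phi h\|\leq C\|\phi\|_{\rm Lip}\|h\|$ and
$\|\phi h\|_{L^1}\leq C\|\phi\|_{L^2(P)}\|h\|$.
\item[(K5)] If $g$ is not renormalizable, its correlations between H\"older
and bounded functions decay exponentially \cite{You98,BLS}. If $Q$ is not
renormalizable, all large iterates of any interval of $X$ contain
$[Q^2(0),Q(0)]$ \cite{dMvS}.
\end{enumerate}
By (K4), $\|\widehat\cL^n(\phi h)\|\leq
C(\|\phi\|_{L^2(P)}+e^{-cn}\|\phi\|_{\rm Lip})\|h\|$. Iterating, we get
\begin{equation}\label{decouple}
\Bigl|\int\prod_i\phi_i\circ g^{s_i}\dd P\Bigr|\leq
\prod_iC\bigl(\|\phi_i\|_{L^2(P)}+e^{-cn}\|\phi_i\|_{\rm Lip}\bigr)
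\qquad\text{if }s_{i+1}-s_i\geq n.
\end{equation}

We will often compare two complex orbits $z_{u+1}=b_u-z_u^2$ and
$z'_{u+1}=b'_u-z_u'^2$, for $s\leq u<t$. If $|b_u|\leq3$ and $|z_t|\leq5/2$,
then $|z_u|\leq5/2$ for all $u$. If in addition $|z_s-z'_s|$ and all the
$|b_u-b'_u|$ are at most $\nu\leq7^{s-t}$, then
\begin{equation}\label{shadow}
|z_t-z'_t|\leq7^{t-s}\nu .
\end{equation}
Finally, we fix
\[
\alpha=\lambda/10,\qquad\theta=\alpha/56,\qquad A=12/\theta .
\]

\subsection{Sizes of pullbacks}

For $x\in X$, let $V_{s,t}(x)$ be the component of
$f_{s,t}^{-1}(B(f_{s,t}(x),\delta))$ containing $x$. Its \emph{degree} is the
degree of $f_{s,t}$ on it. Likewise, let $U_j$ be the component of
$g^{-j}(B(y_j,\delta))$ containing $y$.

\begin{lem}\label{size}
For $\delta'\in(0,\delta]$ there are $N'\geq1$ and $\nu>0$ with the following
property. Let $W_s,\dots,W_t\subset\C$ be connected sets meeting $X$, with
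$\diam W_t\leq2\delta$. Assume that each $Q(W_u)$ lies within $\nu$ of
$W_{u+1}$. Then $\diam W_u\leq\delta'$ for $u\leq t-N'$.
\end{lem}

\begin{proof}
Choose $N'$ with $Ce^{-\lambda N'}\leq\delta'$ in (K1), and take
$x\in W_t\cap X$. If $\nu$ is small, \eqref{shadow} gives
$Q^j(W_{t-j})\subset B(x,3\delta)$ for $N'\leq j\leq2N'$. Hence
$\diam W_{t-j}\leq\delta'$ for these $j$. Now repeat from time $t-N'$.
\end{proof}

\begin{lem}\label{telescope}
There is $C_0$ with the following property. If $V_{s,v}(x)$ has degree at most
$D$ for $v_1\leq v\leq v_2$, and $v_2-v_1\geq C_0D$, then
\[
B\bigl(x,\ e^{(v_2-v_1)/(C_0D)}\diam V_{s,v_2}(x)\bigr)\subset V_{s,v_1}(x).
\]
The same holds for the sets $U_j$.
\end{lem}

\begin{proof}
Apply Lemma~\ref{size} with $\delta'=\delta/3$. For $v'\geq v+N'$, the set
$V_{s,v'}(x)$ lies in a component $V'$ of
$f_{s,v}^{-1}(B(f_{s,v}(x),\delta/2))$. The annulus
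$V_{s,v}(x)\setminus\overline{V'}$ has modulus at least $\log2/(2\pi D)$.
Adding the moduli of nested annuli, we find that $V_{s,v_2}(x)$ is surrounded
in $V_{s,v_1}(x)$ by an annulus of modulus at least $c(v_2-v_1)/D$. This gives
the inclusion. The proof for $g$ is identical.
\end{proof}

\begin{lem}\label{base}
Let $K>1$. For $n$ large, $p=\lceil\sqrt{\log n}\rceil$, $y\in Y$ and
$0\leq j\leq n-p$, we have $B(y,K\diam U_{j+p})\subset U_j$.
\end{lem}

\begin{proof}
Let $j\leq n$. Suppose that the pullback of $B(y_j,\delta)$ along the orbit
contains $0$ after $n_1<n_2<\cdots$ steps. After $n_i$ steps it also contains
$g^{n_{i+1}-n_i}(0)$. By \eqref{CE} and (K1), $n_{i+1}\geq ce^{cn_i}$. Thus
$n_{i+1}\geq n_i^{16}$ except for boundedly many $i$, and $U_j$ has degree at
most $C(\log n)^{1/4}$. Lemma~\ref{telescope} concludes.
\end{proof}

Let $\Sigma$ be the closed half circle with diameter $[0,a_*]$ in the upper
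half plane.

\begin{lem}\label{arc}
There are $n_0\geq1$ and $\rho\in(0,1/10)$ such that any connected set whose
image under $Q^{n_0}$ lies within $5\rho$ of $\Sigma$ has diameter at most
$\delta$.
\end{lem}

\begin{proof}
The set $\Sigma'=Q^{-1}(\Sigma)$ is an arc meeting $\R$ only at $0$ and
$\pm\sqrt{a_*}$. As $0$ is not periodic, $\Sigma'$ contains no critical value
of any $Q^n$. So the components of $Q^{-n}(\Sigma')$ are mapped
homeomorphically to $\Sigma'$.

Cut $\Sigma'$ into finitely many arcs of diameter at most $\delta/2$. The
diameters of their lifts tend to $0$ uniformly. For arcs within $2\delta$ of
$\cJ_Q$, this is (K1). For the others, Koebe's theorem bounds the diameter of
a lift by $C$ times its distance to $\cJ_Q$. Hence, for some $n_0$, the
components of $Q^{-n_0}(\Sigma)$ have diameter less than $\delta$. We choose
$\rho$ by compactness.
\end{proof}

\subsection{Selection of parameters}

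\begin{prop}\label{selection}
Condition \eqref{H} holds on an open subset of $(a_*-\epsilon,a_*+\epsilon)$
whose complement has measure at most $\epsilon e^{-L/8}$.
\end{prop}

\begin{proof}
The left side of \eqref{H} is upper semicontinuous in $a$, so the condition is
open. Fix $y$. By Fubini's theorem and Markov's inequality, it suffices to show
that the parameters for which $|f_{0,n}(0)|\leq2e^{-L}$ for some
$1\leq n\leq L^A$ have measure at most $\epsilon e^{-L/4}$.

We start with two estimates for $Q$. Let $z\in X$ satisfy $|Q^jz|\geq e^{-L}$
for $0\leq j<q$. Then
\begin{equation}\label{exp1}
|(Q^q)'(z)|\geq e^{\lambda q-CL^2}.
\end{equation}
Indeed, pull back $B(Q^qz,e^{-CL^2})$ along the orbit. By (K1), the pullbacks
are too small to contain $0$ after $O(L)$ steps. Before that, each step
multiplies the radius by at most $e^L$, so they avoid $0$ if $C$ is large. The
inverse branch thus exists, and \eqref{exp1} follows from (K1) and Cauchy's
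estimate. If moreover $|Q^qz|\leq3e^{-L}$, then
\begin{equation}\label{exp2}
|z|\,|(Q^q)'(z)|\geq e^{-L/4}/8 .
\end{equation}
Indeed, suppose that the $i$-th pullback of $B(0,e^{-L/4})$ contains $0$. Its
diameter is then at least $e^{-L}$, so $i\leq CL$. But $|Q^i(0)|<e^{-L/4}$,
which contradicts \eqref{CE}. So the inverse branch exists and omits $0$, and
Koebe's $1/4$ theorem gives \eqref{exp2}.

During $L^4$ steps, the orbits of the $f_j$ stay within $\sqrt\epsilon$ of
orbits of $Q$. So \eqref{exp1} and \eqref{exp2} hold up to a factor $2$ for
such segments of orbits avoiding $[-2e^{-L},2e^{-L}]$. Cutting a longer
segment into blocks, we see that its derivative is at least $e^{\lambda q/2}$
if its length $q$ exceeds $L^4$.

Write $x_j=f_{0,j}(0)$ and $D_j=\prod_{i=1}^j(-2x_i)$. Consider a parameter
$a$ for which $n\leq L^A$ is the first positive time with $|x_n|\leq2e^{-L}$.
By \eqref{CE}, $n>L^4$. The preceding estimates and (K2) give
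\[
\sum_{j<n}\frac1{|D_j|}\leq C,\qquad
\Bigl|\sum_{j<n}\frac1{D_j}\Bigr|\geq c,\qquad
\frac{|D_{j-1}|}{|x_j|}\leq16e^{L/4}|D_{n-1}|\quad(1\leq j<n).
\]
Set $\ell=e^{-2L/3}/|D_{n-1}|$. Change each $a_j$ by at most $\ell$, and let
$\tilde x_j$ be the new critical orbit. We have
$\tilde x_{j+1}-x_{j+1}=\tilde a_j-a_j-(\tilde x_j+x_j)(\tilde x_j-x_j)$. By
induction on $j\leq n$,
\[
|\tilde x_j-x_j|\leq C\ell|D_{j-1}|,\qquad
\sum_{1\leq i<j}\frac{|\tilde x_i-x_i|}{|x_i|}\leq CL^Ae^{L/4-2L/3}=o(1).
\]
In particular $|\tilde x_n|\leq Ce^{-2L/3}$. By \eqref{CE}, this is false for
the constant sequence $a_*$. Hence $\ell\leq C\epsilon$.

We also get $\tilde D_j/D_j=1+o(1)$. So
$\partial_ax_n=D_{n-1}\sum_{j<n}1/D_j$ has modulus at least $ce^{-2L/3}/\ell$
throughout $[a-\ell,a+\ell]$. The proportion of this interval where
$|x_n|\leq2e^{-L}$ is therefore at most $Ce^{-L/3}$. By Vitali's lemma, the
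parameters with first time $n$ have measure at most $C\epsilon e^{-L/3}$. We
sum over $n\leq L^A$.
\end{proof}

\section{The degree of pullbacks}

In this section, intervals of time $I=[s,t]$ have nonnegative integer
endpoints, and $|I|=t-s\geq1$. Events are subsets of $Y$. For $m=|I|$, we
consider the following ones.
\begin{itemize}
\item $\cB(I)$: some $V_{u,v}(x)$ with $[u,v]\subset I$ has degree larger than
$m^{1/20}$.
\item $\cS(I)$: some $V_{s,t}(x)$ has diameter larger than $\exp(-m^{9/10})$.
\item $\cC(I)$: $|f_{u,v}(0)|\leq\exp(-m^{1/3})$ for some $[u,v]\subset I$.
\item $\cD(I)$: the union of $\cC(I)$ and of the $\cS(I')$ with
$I'\subsetneq I$ and $|I'|\geq m^{1/3}$.
\end{itemize}
We will prove the following result.

\begin{thm}\label{degree}
There is $M_0$ with the following property. Let $\Gamma\geq400/\theta$. If
$\epsilon$ is small enough and \eqref{H} holds, then for all intervals
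$I_1,\dots,I_p$ with disjoint interiors and lengths at least $M_0$,
\[
P\Bigl(\bigcap_i\cB(I_i)\Bigr)\leq\prod_i|I_i|^{-\Gamma/20}.
\]
\end{thm}

We begin with two observations. By Lemma~\ref{telescope}, if $M_0$ is large,
$m=|I|\geq M_0$ and $\cB(I)$ fails, then
\begin{equation}\label{shrink}
\diam V_{u,v}(x)\leq\exp(-m^{9/10})\qquad
\text{for }[u,v]\subset I\text{ with }v-u\geq m/3 .
\end{equation}
In particular $\cS(I)\subset\cB(I)$.

Next, during $L^3$ steps the orbits stay within $\sqrt\epsilon$ of those of
$Q$, by \eqref{shadow}. So \eqref{CE} and (K1) provide a constant $N\geq3$ such
that
\begin{equation}\label{short}
\begin{aligned}
&|f_{u,v}(0)|>\exp(-m^{1/3})&&\text{if }m\geq N\text{ and }
1\leq v-u\leq\min(m,L^3),\\
&\cD(I)=\emptyset&&\text{if }N\leq|I|\leq L^3 .
\end{aligned}
\end{equation}

\subsection{Accidents and weights}

Write $\|h\|_{y,\ell}=\sup_{B(y,\ell)}|h|$. Given $m$, a nonzero polynomial $h$
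and $10\leq\Lambda\leq\sqrt m$, let $E_m(h,\Lambda)$ be the set of $y\in Y$ for
which there is $\ell\in[e^{-6m},1]$ with
\[
\|h\|_{y,10\ell}\leq e^\Lambda\|h\|_{y,\ell}\qquad\text{and}\qquad
|h(y)|\leq e^{-\Lambda^2}\|h\|_{y,\ell}.
\]
Set $E_m(0,\Lambda)=\emptyset$.

\begin{lem}\label{cartan}
The $e^{-8m}$-neighborhood of $E_m(h,\Lambda)$ in $\R$ has Lebesgue measure at
most $Ce^{-c\Lambda}$.
\end{lem}

\begin{proof}
We use Cartan's estimate \cite[Lecture 11]{BLev} in the following form. If
$\|H\|_{0,1}=1$ and $\|H\|_{0,10}\leq e^\Lambda$, then
$\{z\in[-4,4]:|H(z)|\leq e^{-R}\}$ has measure at most $Ce^{-cR/\Lambda}$.

By Vitali's lemma, choose disjoint intervals $(z_i-\ell_i,z_i+\ell_i)$ among
those of the definition, so that any other $(y-\ell,y+\ell)$ meets one of them
with $\ell\leq2\ell_i$. Then $B(y,\ell)\subset B(z_i,5\ell_i)$, so
$|h(y)|\leq e^{\Lambda-\Lambda^2}\|h\|_{z_i,\ell_i}$. By Cauchy's estimate, the
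same holds up to a factor $2$ at the points within $e^{-8m}$ of $y$, and these
lie within $4\ell_i$ of $z_i$. The total measure is at most
$\sum_iCe^{-c\Lambda}\ell_i$.
\end{proof}

For $\zeta\in\C$, define $a_u(\zeta)$ and $f^\zeta_{u,v}$ by putting $\zeta$ in
place of $y$. The critical orbit
\[
x_n(\zeta)=f^\zeta_{0,n}(0)
\]
is a polynomial in $\zeta$. Set $T=T(m)=\lceil m^\theta\rceil$. Let
$E_m=\emptyset$ for $m\leq L^3$, and $E_m=\cC([0,m])$ for $L^3<m\leq L^A$. For
$m>L^A$, let
\[
E_m=Y\cap\bigcup_{0\leq s,n\leq m}
g^{-s}\bigl(E_m(x_n',T^{1/4})\cup E_m(x_n,m^{1/7})\bigr).
\]
The \emph{accident} on $I=[s,s+m]$ is the event $\cA(I)=\{y_s\in E_m\}$. Set
$w(m)=\exp(-m^{\theta/28})$.

\begin{lem}\label{peierls}
If $I_1,\dots,I_p$ have disjoint interiors, then
$P(\bigcap_i\cA(I_i))\leq\prod_iw(|I_i|)$.
\end{lem}

\begin{proof}
We may assume that all lengths exceed $L^3$. The $e^{-10m}$-neighborhood of
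$E_m$ has $P$-measure at most $\exp(-m^{\theta/14})$. For $m>L^A$, this follows
from Lemma~\ref{cartan}, (K3) and $|g'|\leq4$. For $m\leq L^A$, the functions
$y\mapsto f_{u,v}(0)$ are $m4^m$-Lipschitz and $m^{1/3}\geq L$. So \eqref{H}
bounds this measure by $me^{-L/8}$, while $m^{\theta/14}\leq L^{6/7}$.

Let $p_k$ be the number of intervals with length in $[2^k,2^{k+1})$, and let
$B_k$ be the intersection of their accidents. Keep one of these intervals out
of every $K$, where $K$ is a large constant. Their left endpoints are
$K2^k$-separated. Apply \eqref{decouple} to Lipschitz functions equal to $1$ on
$E_m$ and to $0$ outside the above neighborhood. We get
$P(B_k)\leq\exp(-cp_k2^{k\theta/14})$. Since $\sum_{k\geq2}k^{-2}<1$,
\[
P\Bigl(\bigcap_kB_k\Bigr)\leq\prod_kP(B_k)^{1/k^2}
\leq\prod_k\exp\bigl(-cp_k2^{k\theta/14}/k^2\bigr).
\]
All the relevant $k$ are large, so this is the required bound.
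\end{proof}

Events on disjoint intervals are not independent. The following device lets us
compute as if they were. A \emph{witness} in $I$ is a finite family of
subintervals $I_i$ of $I$ with disjoint interiors. Its event is
$\bigcap\cA(I_i)$ and its weight is $\prod w(|I_i|)$. The empty witness has
event $Y$ and weight $1$. For an event $E$, let $[E]_I$ be the least total
weight of a set of witnesses in $I$ whose events cover $E$.

The quantity $[E]_I$ is monotone and subadditive in $E$, and does not increase
when $I$ is enlarged. Moreover
\begin{equation}\label{weights}
P(E)\leq[E]_I,\qquad[E'\cap E'']_I\leq[E']_{I'}[E'']_{I''}
\end{equation}
when $I',I''\subset I$ have disjoint interiors. The first inequality is
Lemma~\ref{peierls}. For the second, take unions of witnesses. We write
$[\cB(I)]$ for $[\cB(I)]_I$, and similarly for the other events.

\subsection{Chains with many folds}\label{sec:folds}

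A \emph{chain} on $[s,t]$ is a sequence of connected open sets
$W_s,\dots,W_t\subset\C$ meeting $X$, with $\diam W_t\leq2\delta$, such that
$f_u(W_u)$ lies within
\[
\nu_u=\sqrt\epsilon\,e^{-\lambda(t-u)}
\]
of $W_{u+1}$. It is \emph{exact} if $f_u(W_u)\subset W_{u+1}$. A time $u<t$ is
a \emph{fold} if $W_u=-W_u$. The successive images of $V_{s,t}(x)$ form an
exact chain, and its degree is $2$ to the power of the number of folds.

By \eqref{shadow}, $f_{u,v}(W_u)$ lies within $7^{v-u}\nu_v$ of $W_v$ whenever
this number is at most $1$. If $u$ is a fold, then $W_u$ contains either $0$ or
a loop with odd winding number around $0$. The maximum principle then gives,
for two folds $u<v$,
\begin{equation}\label{link}
|f_{u,v}(0)|\leq\sup_{W_u}|f_{u,v}|\leq\diam W_v+7^{v-u}\nu_v ,
\end{equation}
under the same proviso. For an exact chain, the last term and the proviso
disappear.

We enlarge $N$ so that the inequalities in the next proof hold. We then fix
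$\delta'\leq\delta/2$ with $2\delta'<\min_{1\leq j<N}|Q^j(0)|$, and take $N'$
from Lemma~\ref{size}. Set $\omega(m)=2+\log_2\log(2m/\alpha)$. For $m=|I|$ and
real $j\geq0$, let $\cF(I,j)$ be the event that $I$ carries
\begin{itemize}
\item an exact chain with more than $N'+\omega(m)+j$ folds, or
\item a chain with more than $N'+\omega(m)+\frac2\alpha\log m+j$ folds.
\end{itemize}

\begin{lem}\label{folds}
Assume that $[\cD(I')]\leq|I'|^{-3}$ for all $I'\subset I$ with $|I'|>L^3$.
Then $[\cF(I,j)]\leq|I|e^{-\Gamma j}$.
\end{lem}

\begin{proof}
Take a chain on $I=[s,t]$ as in the definition. Let $u_0>\dots>u_k$ be its
folds in $[s,t-N']$. There are at most $N'+k$ folds in all. On $[s,t-N']$ the
sets $W_u$ have diameter at most $\delta'$. Call $[u_i,u_{i-1}]$ the $i$-th
\emph{link}, and let $m_i$ be its length. By \eqref{link} and the choice of
$\delta'$, we have $m_i\geq N$.

The $i$-th link is \emph{long} if the chain is not exact and
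$m_i>\alpha(t-u_{i-1})$. A long link multiplies the distance to $t$ by at least
$1+\alpha$, so there are at most $\frac2\alpha\log|I|$ of them. A link with
$i\geq2$ which is not long is \emph{fast} if $m_i>m_{i-1}^2$, and \emph{tight}
otherwise.

\emph{If link $i$ is tight, then $\cD([u_i,u_{i-2}])$ holds.} This interval has
length at most $2m_{i-1}^2$. Set $m'=\lfloor\alpha m_{i-1}\rfloor$ and
$v=u_{i-1}+m'$. Then $m'\geq(2m_{i-1}^2)^{1/3}$ and
$7^{m'}\nu_v\leq\sqrt\epsilon$. So $f_{u_{i-1},v}(W_{u_{i-1}})$ has diameter
less than $\delta$, and $W_{u_{i-1}}$ lies in some $V_{u_{i-1},v}(x)$. Either
$\cS([u_{i-1},v])$ holds, or $\diam W_{u_{i-1}}\leq\exp(-m'^{9/10})$. In the
second case, as link $i$ is not long, \eqref{link} gives
\[
|f_{u_i,u_{i-1}}(0)|\leq\exp(-m'^{9/10})+e^{-\lambda m_{i-1}/2}
\leq\exp\bigl(-(2m_{i-1}^2)^{1/3}\bigr).
\]
Thus $\cC([u_i,u_{i-2}])$ holds.

Now consider a \emph{run}, that is, consecutive links of which none is tight
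except perhaps the first. Its total length is at most $2/\alpha$ times the
length of its last link. This is clear if the last link is long, and follows
by induction if it is fast. Also, a fast link never follows a long one: if
link $i-1$ is long and $m_i>m_{i-1}^2$, then
$m_i>(1+\alpha)m_{i-1}>\alpha(t-u_{i-1})$. So the fast links of a run come at
its beginning. Their lengths are at least squared at each step. Apart from the
first link, a run of total length $l$ therefore has at most $\log_2\log l$ fast
links.

Set $i_0=0$, and let $i_q$ be the first tight index $\geq i_{q-1}+2$, as long
as there is one. We obtain intervals $I_q=[u_{i_q},u_{i_q-2}]$,
$1\leq q\leq p$, with disjoint interiors, on which $\cD$ holds. By
\eqref{short}, $|I_q|>L^3$. The links with indices strictly between $i_{q-1}$
and $i_q$ form a run whose last link lies in $I_q$. The links after $i_p$ form
a run too. Hence the gap between $I_q$ and $I_{q-1}$ (or $u_0$, if $q=1$) is at
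most $(2/\alpha-1)|I_q|$. Moreover, the number of links which are not long is
at most $\omega(|I|)+\sum_q\omega(|I_q|)$.

It follows that $\sum_q\omega(|I_q|)>j$, and in particular $p\geq1$. The family
$(I_q)$ is determined by $u_0$, the lengths and the gaps. By \eqref{weights},
\[
[\cF(I,j)]\leq|I|e^{-\Gamma j}\sum_{p\geq1}
\Bigl(\sum_{l>L^3}\frac{2l}\alpha\,l^{-3}e^{\Gamma\omega(l)}\Bigr)^p .
\]
Since $e^{\Gamma\omega(l)}$ grows like a power of $\log l$, the inner sum is at
most $1/2$ for small $\epsilon$.
\end{proof}

\subsection{Close returns of the critical point}\label{sec:returns}

\begin{prop}\label{returns}
Let $m=|I|>L^A$ and $T=\lceil m^\theta\rceil$. Then
\[
\cC(I)\subset\cA(I)\cup\bigcup_{I'\subset I,\ |I'|=T}\cB(I')
\cup\bigcup_{I'\subset I,\ |I'|\leq2T^2}\cF(I',\log T).
\]
\end{prop}

\begin{proof}
Suppose that $y$ belongs to the left side and not to the right side. Shifting
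time, we may assume that
\[
|x_n(y)|\leq\exp(-m^{1/3})\quad\text{for some }n\leq m,
\]
that none of the events $\cB$, $\cF$ of the statement occurs within $[0,n]$,
and that $y$ lies in no $E_m(x'_v,T^{1/4})$ or $E_m(x_v,m^{1/7})$ with
$v\leq m$. By \eqref{short}, $n>L^3$. Note that $T\geq(\log1/\epsilon)^2$ and
$m^{1/7}\geq cT^{8/\alpha}$. We write $B(\ell)$ for $B(y,\ell)$.

\medskip\noindent\emph{Step 1: the scale of the base.}
Let $\xi(\zeta)=\epsilon\psi(g^{n-1}\zeta)$, so that
\begin{equation}\label{square}
x_{n-1}^2=a+\xi-x_n .
\end{equation}
The value $\xi(y)$ and all the critical values of $\xi$ are $O(\epsilon)$.
Define $r_2<r_1$ by $\|\xi\|_{y,r_2}=\rho/2$ and $\|\xi\|_{y,r_1}=\rho$. Then
$r_1\geq5^{-n}$. Choose $\zeta_0\in\partial B(r_2)$ with
$|\xi(\zeta_0)|=\rho/2$.

Join $\xi(\zeta_0)$ to $-a_*$ by following the circle $\{|\xi|=\rho/2\}$ and
then the arc $-\Sigma$. On this path choose points
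$\xi_0=\xi(\zeta_0),\xi_1,\dots,\xi_q=-a_*$ with
$|\xi_{i+1}-\xi_i|\leq\rho/50$ and $q\leq C$. Analytic continuation from
$\zeta_0$ gives inverse branches $\tau_i$ of $\xi$ on the disks
$B(\xi_i,\rho/4)$. They are univalent and omit $y$. By Koebe's theorem, there
is a constant $C_1\geq1$ such that
\begin{equation}\label{path}
\tau_i(B(\xi_i,\rho/5))\subset B(r)\quad\text{for all }i,
\qquad\text{where }r=C_1r_1 .
\end{equation}

By (K1) and compactness, every disk of radius $\delta$ centered on $Y$ contains
a point where the Green function of $g$ is at least $c$. Let $k$ be the integer
part of $\log_2\log(1/\epsilon)+C$. If $C$ is large, $U_{n-k}$ contains a point
where $|\xi|>\rho$, so $r_1\leq\diam U_{n-k}$. Set
$p=\lceil\sqrt{\log n}\rceil$ and $n'=n-k-p$. Then $n'\geq n/2$ and
$2^{n-n'}\leq T$. Lemma~\ref{base} with $K=eC_1$ gives
\begin{equation}\label{nested}
B(e^{i+1}r)\subset U_{n'-ip}\qquad(0\leq ip\leq n').
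\end{equation}
In particular $\log|\xi|\leq C2^{n-n'}\leq CT$ on $B(er_1)$. The three circles
theorem then yields
\begin{equation}\label{margin}
\log(r_1/r_2)\geq c/T .
\end{equation}

\medskip\noindent\emph{Step 2: a recent time at which the curve is bounded.}
Set $\kappa=T^{-1/5}$. We construct radii $\ell_u\leq re^{\kappa(n'-u)}$, for
$0\leq u\leq n'$, with $|x_u|\leq5$ on $B(\ell_u)$. As $\kappa p\leq1/2$,
\eqref{nested} shows that such radii satisfy
\begin{equation}\label{mid}
B(\ell_u)\subset U_j\quad\text{for some }j\geq(n'+u)/2 .
\end{equation}
Start with $\ell_0=re^{\kappa n'}$. Given $\ell_u$, we have $|a_u|\leq3$ on
$B(\ell_u)$ by \eqref{mid}, so $|x_{u+1}|\leq30$ there. If $|x_{u+1}|\leq5$ on
$B(e^{-\kappa}\ell_u)$, set $\ell_{u+1}=e^{-\kappa}\ell_u$. Otherwise we call
$u+1$ a \emph{cut}, and set $\ell_{u+1}=\ell_u/20$. Since $|x_{u+1}(y)|\leq2$,
the Schwarz lemma gives $|x_{u+1}|\leq5$ on $B(\ell_{u+1})$. All the radii lie
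in $[100^{-m},1]$.

\emph{Every cut $v\leq n'-T^2$ is followed by another one within time $T$.} By
the definition of a cut and Cauchy's estimate, the supremum of
$\ell_{v-1}|x'_v|$ is at least $3$ on $B(e^{-\kappa}\ell_{v-1})$ and at most
$C/\kappa$ on $B(e^{-\kappa/2}\ell_{v-1})$. So the convex function
$\log\ell\mapsto\log\|x'_v\|_{y,\ell}$ has slope at most
$C\kappa^{-1}\log(1/\kappa)=o(T^{1/4})$ for $\ell\leq e^{-\kappa}\ell_{v-1}$.
Hence
\[
\|x'_v\|_{y,10\ell_v}\leq e^{T^{1/4}}\|x'_v\|_{y,\ell_v},\qquad
\ell_v\|x'_v\|_{y,\ell_v}\geq e^{-T^{1/4}}.
\]
Since $y\notin E_m(x'_v,T^{1/4})$, we get $\ell_v|x'_v(y)|\geq e^{-2\sqrt T}$.

Let $B'=B(\delta e^{-\kappa T}\ell_v/100)$ and $W=x_v(B')$. Then
\[
\diam W\geq c\exp(-T^{4/5}-2\sqrt T)>\exp(-T^{9/10}).
\]
Assume that there is no cut in $(v,v+T]$. Then $|x_{v+T}|\leq5$ on
$B(e^{-\kappa T}\ell_v)$, so $\diam x_{v+T}(B')\leq\delta/2$. By \eqref{mid} and
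(K1), the functions $a_u$ with $u\leq v+T$ vary by at most
$e^{-\lambda(T^2/2-T)}$ on $B'$. So \eqref{shadow} gives
$\diam f_{v,v+T}(W)<\delta$, and $W\subset V_{v,v+T}(x_v(y))$. As
$\cB([v,v+T])$ fails, this contradicts \eqref{shrink}.

We are now in one of two situations.
\begin{enumerate}
\item[(a)] There is $v\in[n'-2T^2,n']$, $v\geq0$, with $\ell_v\geq r$. We set
$\ell=r_1$. Let $\Omega$ be the component containing $y$ of the set of
$\zeta\in B(r)$ with $\dist(\xi(\zeta),-\Sigma)<2\rho$. It contains $B(\ell)$
and all the sets in \eqref{path}.
\item[(b)] There is no such $v$. Then $n'>2T^2$ and there is a cut at or before
$n'-2T^2$. So the last cut $v$ satisfies $v>n'-T^2$, and
$\ell_{v-1}\leq re^{-\kappa T^2}\leq r_1$. We set $\ell=\ell_{v-1}$ and
$\Omega=B(\ell)$.
\end{enumerate}
In both cases, $n-v\leq3T^2$ and $B(\ell)\subset\Omega\subset U_{n'}$. On
$\Omega$, we have $|x_v|\leq30$, and $\xi$ stays within $2\rho$ of $-\Sigma$.
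With $d=\deg\psi$, the last property gives $|g^{n-1}|\leq C\epsilon^{-1/d}$,
hence $|g^u|\leq C\epsilon^{-1/(2d)}$ for $u\leq n-2$. Thus, for
$\zeta\in\Omega$,
\begin{equation}\label{noise}
|a_u(\zeta)-a_*|\leq C\sqrt\epsilon\quad(u\leq n-2),\qquad
|a_u(\zeta)-a_u(y)|\leq C\epsilon e^{-\lambda(n'-u)}\quad(u\leq n').
\end{equation}

\medskip\noindent\emph{Step 3: a bounded substitute for $x_n$.}
The function $x_n$ may be enormous on $\Omega$, so we keep only some of its
factors. For $v\leq u\leq n$, let $\cZ_u$ be the component of
\[
\{(\zeta,z)\in\Omega\times\C:\ |f^\zeta_{u,n}(z)|<\rho\}
\]
containing $(y,x_u(y))$. Let $W_u$ be its projection to the $z$-plane. The map
$(\zeta,z)\mapsto(\zeta,a_u(\zeta)-z^2)$ is proper from $\cZ_u$ onto
$\cZ_{u+1}$. It has degree $2$ if $\cZ_u$ is invariant under $z\mapsto-z$, and
degree $1$ otherwise. In the first case $W_u=-W_u$.

The set $Q(W_{n-1})$ lies within $4\rho$ of $\Sigma$. By \eqref{noise} and
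Lemma~\ref{arc}, $\diam W_{n-n_0}\leq\delta$. As $n-n'\to\infty$ when
$\epsilon\to0$, Lemma~\ref{size} gives $\diam W_{n'}\leq\delta$. By
\eqref{noise} again, $W_v,\dots,W_{n'}$ is a chain. It has no fold if $v=n'$.
Otherwise $\cF([v,n'],\log T)$ fails, so it has at most $\frac5\alpha\log T$
folds. The proper map $\cZ_v\to\cZ_n=\Omega\times B(0,\rho)$ therefore has
degree
\[
D\leq2^{n-n'}T^{5/\alpha}\leq T^{6/\alpha}.
\]
For $(\zeta,\sigma)\in\cZ_n$, let $(\zeta,z_1),\dots,(\zeta,z_D)$ be its
preimages, with multiplicity, and set
\[
\Phi(\zeta,\sigma)=\prod_{i=1}^D\frac{x_v(\zeta)-z_i}{33},\qquad
\Phi_0(\zeta)=\Phi(\zeta,0).
\]
The function $\Phi$ is holomorphic. Since $|z_i|\leq5/2$, we have $|\Phi|\leq1$.

Let $\ell'=e^{-T^3}\ell\in[e^{-6m},1]$. By the Schwarz lemma and
\eqref{shadow}, $|x_n|\leq\rho/2$ on $B(10\ell')$. If we had
$\|x_n\|_{y,\ell'}\geq\exp(-m^{1/7})$, then $y$ would lie in
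$E_m(x_n,m^{1/7})$, because $m^{1/3}\geq m^{2/7}+m^{1/7}$. So
$|x_n|\leq\exp(-m^{1/7})$ on $B(\ell')$. The graph of $x_v$ over $B(\ell')$ lies
in $\cZ_v$, so $\Phi(\zeta,x_n(\zeta))=0$ there. The Schwarz lemma in the
variable $\sigma$ gives
\begin{equation}\label{flat}
|\Phi_0|\leq\rho^{-1}\exp(-m^{1/7})\leq\exp(-cT^{8/\alpha})
\qquad\text{on }B(\ell').
\end{equation}

\medskip\noindent\emph{Step 4: propagation.}
In case (b), the three circles theorem and \eqref{flat} give
$\log|\Phi_0|\leq-c\kappa T^{8/\alpha-3}$ on $B(e^{-\kappa}\ell)$. But $v$ is a
cut, so this disk contains a point where $|x_v|>5$. At that point,
$\log|\Phi_0|\geq-CD\geq-CT^{6/\alpha}$. As $2/\alpha\geq20$, this is a
contradiction.

In case (a), the three circles theorem and \eqref{margin} give
\begin{equation}\label{small}
\log|\Phi_0|\leq-cT^{8/\alpha-4}
\end{equation}
on the closure of $B(r_2)$, hence on the segment $[\zeta_0,y]$. So
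$\Phi_0\circ\tau_0$ satisfies this bound on an arc joining the center of
$B(\xi_0,\rho/5)$ to its boundary. Seen from $B(\xi_0,\rho/10)$, such an arc
has harmonic measure at least $c$, by Beurling's projection theorem. So
$\Phi_0\circ\tau_0$ satisfies \eqref{small} on $B(\xi_0,\rho/10)$, with a
smaller $c$. After $q\leq C$ further applications of the three circles theorem,
so does $\Phi_0\circ\tau_q$ on $B(-a_*,\rho/10)$.

Let $\zeta$ be in the image of this last disk under $\tau_q$. One of the $D$
factors of $\Phi_0(\zeta)$ has modulus at most
$\exp(-cT^{2/\alpha-4})\leq\exp(-cT^{16})$. The corresponding point $z_i$
satisfies $f^\zeta_{v,n}(z_i)=0$. By \eqref{shadow},
\[
|x_n(\zeta)|\leq33\cdot7^{3T^2}\exp(-cT^{16})<\rho/50 .
\]
By \eqref{square}, the function $(x_{n-1}\circ\tau_q)^2$ differs from
$\xi\mapsto a_*+\xi$ by less than $\rho/20$ on $B(-a_*,\rho/10)$. By Rouch\'e's
theorem it has a simple zero. This is impossible for a square.
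\end{proof}

\subsection{Proof of Theorem \ref{degree}}

We prove by induction on $|I|$ that
\begin{equation}\label{induction}
[\cF(I,j)]\leq|I|e^{-\Gamma j}\qquad\text{for all }j\geq0 .
\end{equation}
First note what this gives. Suppose that \eqref{induction} holds for all
subintervals of $I'$, and that $l=|I'|\geq M_0$. On $\cB(I')$, some subinterval
carries an exact chain with more than $\frac1{20}\log_2l$ folds. If $M_0$ is
large, this exceeds $N'+\omega(l)+0.06\log l$. Hence
\begin{equation}\label{B}
[\cS(I')]\leq[\cB(I')]\leq l^{3-0.06\,\Gamma}\leq l^{-\Gamma/20}.
\end{equation}

Now assume \eqref{induction} for all lengths less than $|I|$. Let $I'\subset I$
have length $l>L^3$. If $l\leq L^A$, then $\cC(I')=\cA(I')$ has weight at most
$w(l)\leq l^{-4}$. If $l>L^A$, we apply Proposition~\ref{returns}. It involves
only intervals shorter than $I'$, so
\[
[\cC(I')]\leq w(l)+l\,T^{-\Gamma/20}+l^3T^{-\Gamma}\leq l^{-4},
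\]
because $T\geq l^\theta$ and $\Gamma\theta\geq400$. The events $\cS$ in
$\cD(I')$ also concern shorter intervals. By \eqref{B},
\[
[\cD(I')]\leq l^{-4}+l^{2-\Gamma/60}\leq l^{-3}.
\]
Lemma~\ref{folds} now gives \eqref{induction} for $I$. So \eqref{B} holds for
all intervals of length at least $M_0$, and the theorem follows from
\eqref{weights}.\qed

\section{The invariant measures}\label{sec:measures}

We now prove Theorem~\ref{criterion}. Take $\Gamma=\max(400/\theta,100\gamma)$.
We may increase $M_0$, independently of $\epsilon$.

A time $t$ is \emph{$M$-good} if $\cB([t-m,t])$ fails for all $M\leq m\leq t$.
For $M\geq M_0$ and $1\leq H\leq t$, Theorem~\ref{degree} gives
\begin{equation}\label{good}
\begin{aligned}
&P(t\text{ is not $M$-good})\leq M^{-\Gamma/30},\\
&P(\text{no time of }[t-H,t]\text{ is $M_0$-good})\leq H^{-\Gamma/30}.
\end{aligned}
\end{equation}
For the second bound, go backwards from $t$. We find adjacent intervals on
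which $\cB$ holds, with lengths $m_i\geq M_0$ and $\prod m_i\geq\sum m_i>H$. The
probability is thus at most
$H^{-\Gamma/30}\sum_{p\geq1}(\sum_{m\geq M_0}m^{-\Gamma/60})^p$.

\subsection{Densities in the fibers}

From now on $\mathrm{d}x$, $|\cdot|$ and $\|\cdot\|_1$ refer to normalized
Lebesgue measure on $X$. Let $\cL_{s,t}$ be the transfer operator of $f_{s,t}$
on $L^1(X)$. Let $\cP_m$ be the partition of $X$ into
$2^{\lfloor\sqrt m\rfloor}$ equal intervals. For $h\geq0$, set
\[
d_m(h)=\inf\bigl\{\|h-h'\|_1:\ 0\leq h'\leq h,\
h'\text{ is constant on the atoms of }\cP_m\bigr\}.
\]
This quantity is subadditive in $h$, nonincreasing in $m$, and at most
$\|h\|_1$.

\begin{lem}\label{regular}
If $t$ is $M$-good and $t-s\geq M\geq M_0$, then for $h\geq0$,
\[
d_M(\cL_{s,t}h)\leq2e^{-M^{1/4}}\|h\|_1+d_{t-s}(h).
\]
\end{lem}

\begin{proof}
Let $m=|I|\geq M_0$, and assume that $\cB(I)$ fails. Let $[u,v]\subset I$ with
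$v-u\geq m/3$, and let $m'\geq m/3$. We claim that
\begin{equation}\label{onestep}
d_{m'}(\cL_{u,v}h)\leq e^{-m^{1/4}}\|h\|_1+d_m(h).
\end{equation}
It suffices to treat $h=1_J$ with $J\in\cP_m$. Set $\sigma=2^{-\sqrt m/4}$ and
$D=m^{1/20}$. Call $x\in J$ \emph{regular} if
$\dist(x,\partial J)>\exp(-m^{9/10})$ and $f_{u,v}$ has an inverse branch on
$B(f_{u,v}(x),\sigma)$ sending the center to $x$.

Cover $X$ by boundedly many disks $B(z,\delta/4)$. Suppose that $x\in J$ has no
such branch and that $f_{u,v}(x)\in B(z,\delta/4)$. Let $W$ be the component of
$f_{u,v}^{-1}(B(z,\delta/2))$ containing $x$. It lies in $V_{u,v}(x)$. In
conformal coordinates, $f_{u,v}|_W$ is thus a Blaschke product of degree at
most $D$, and $f_{u,v}(x)$ is within $\sigma$ of one of its critical values.
Hence $x$ lies in one of at most $D^2$ hyperbolic disks of $W$ of radius
$C\sigma^{1/D}$. By Koebe's theorem, each of them meets $\R$ in a set of
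measure at most $C\sigma^{1/D}\Leb(W\cap\R)$. For fixed $z$, the sets $W$ are
disjoint, and by \eqref{shrink} they lie within $\exp(-m^{9/10})$ of $J$. So
the points of $J$ which are not regular have measure at most
$CD^2\sigma^{1/D}|J|$.

If $x$ is regular, the atom of $\cP_{m'}$ containing $f_{u,v}(x)$ has length at
most $C\sigma^2$. It pulls back to an interval of $J$ around $x$, with
distortion at most $1+C\sigma$. These intervals are equal or have disjoint
interiors. Therefore
$d_{m'}(\cL_{u,v}1_J)\leq C(D^2\sigma^{1/D}+\sigma)|J|\leq e^{-m^{1/4}}|J|$,
which proves \eqref{onestep}.

Set $m_0=t-s$ and $m_{i+1}=\lfloor m_i/2\rfloor$, until we reach
$m_q\in[M,2M)$. Apply \eqref{onestep} with $I=[t-m_i,t]$ to go from $t-m_i$ to
$t-m_{i+1}$, and finally from $t-m_q$ to $t$. The errors add up to at most
$2e^{-M^{1/4}}\|h\|_1$.
\end{proof}

\begin{lem}\label{memory}
Assume that $Q$ is not renormalizable. Let $n$ be large and
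$K=\lfloor\sqrt n\rfloor$. Outside an event of probability $n^{-\gamma}$, every
$h$ of zero mean which is constant on the atoms of $\cP_K$ satisfies
$\|\cL_{0,n}h\|_1\leq\exp(-n^{1/10})\|h\|_1$.
\end{lem}

\begin{proof}
Choose $J_0\in\cP_{M_0}$ whose closure lies in $(Q^2(0),Q(0))$. By (K5), there
is $n_1$ such that, for small $\epsilon$, $f_{t,t+n_1}(J)\supset J_0$ for all
$t$ and all $J\in\cP_{M_0}$. Then $\cL_{t,t+n_1}1_J\geq4^{-n_1}1_{J_0}$.

By \eqref{good}, we may assume that all times up to $n$ are $K$-good, and that
there are $M_0$-good times $t_i\in[(3i-2)K,(3i-1)K]$ for
$1\leq i\leq q=\lfloor n/3K\rfloor$. Set $s_0=0$, $s_i=t_i+n_1$ and
$\eta=2e^{-K^{1/4}}$. Normalize $\|h\|_1=1$.

We write inductively $\cL_{0,s_i}h=h_i^+-h_i^-$, where $h_i^\pm\geq0$ have the
same mass $\varrho_i\leq1$ and $d_K(h_i^\pm)\leq i\eta$. We start with the
positive and negative parts of $h$, and we stop if $\varrho_i\leq4q\eta$.
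Otherwise, Lemma~\ref{regular} gives
\[
d_{M_0}(\cL_{s_i,t_{i+1}}h_i^\pm)\leq\varrho_i/2,\qquad
d_K(\cL_{s_i,s_{i+1}}h_i^\pm)\leq(i+1)\eta .
\]
By the first inequality, $\cL_{s_i,s_{i+1}}h_i^\pm\geq c\varrho_i1_{J_0}$. We
subtract this function to define $h_{i+1}^\pm$, which does not change $d_K$. In
the end, $\|\cL_{0,n}h\|_1\leq2\max(4q\eta,e^{-cq})$.
\end{proof}

\subsection{Consequences}

Let $\mm=P\times\mathrm{d}x$, $\mu_t=F^t_*\mm$ and $h_{s,t}=\cL_{s,t}1$. We
write $Z_y$ for the fiber of a set $Z$ over $y$.

\begin{proof}[Proof of the first conclusion]
Let $Z=F^{-1}(Z)$ have $\mm(Z)>0$. By ergodicity of $P$, we have $|Z_y|>0$ for
almost every $y$. Approximate $1_{Z_y}$ in $L^1$ by a step function, and apply
Lemma~\ref{regular}. At all large $M_0$-good times $t$, the function
$\cL_{0,t}1_{Z_y}$ is within $|Z_y|/2$ in $L^1$ of a function bounded by
$C|Z_y|$. It is supported in $Z_{y_t}$, so $|Z_{y_t}|\geq1/(2C)$. We have
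$\mm(Z)=\int|Z_{y_t}|\dd P$ for all $t$. Letting $t\to\infty$ and using
\eqref{good}, we get $\mm(Z)\geq c$. So, modulo $\mm$, the invariant
$\sigma$-algebra is generated by finitely many atoms.

For any Borel set $Z$ and $t\geq M\geq M_0$, Lemma~\ref{regular} and
\eqref{good} give
\[
\mu_t(Z)=\int\!\!\int_{Z_{y_t}}h_{0,t}\dd x\dd P
\leq M^{-\Gamma/30}+2e^{-M^{1/4}}+2^{\sqrt M}\mm(Z).
\]
The densities of the $\mu_t$ with respect to $\mm$ are therefore uniformly
integrable. A weak limit of their Ces\`aro averages is an invariant measure,
absolutely continuous with respect to $\mm$, which charges every atom. Its
normalized restrictions to the atoms are ergodic. The basin of each of them is
invariant, so it contains almost all of the atom. By (K3), these basins cover
Lebesgue almost all of $Y\times X$. Hence there is no other ergodic absolutely
continuous measure.

For almost every $y$, the event $\cB([0,t])$ fails for all large $t$. Apply the
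proof of \eqref{onestep} with $[u,v]=I=[0,t]$. By the Borel--Cantelli lemma,
almost every $x$ is regular for all large $t$. Cauchy's estimate and
\eqref{shrink} then give
\[
|f_{0,t}'(x)|\geq2^{-\sqrt t/4}\exp(t^{9/10})\to\infty .
\]
So the Birkhoff sums of $\log|2x|$ tend to $+\infty$ almost everywhere. This
function is bounded above, hence integrable for each of our ergodic measures.
Birkhoff sums of an integrable function can tend to $+\infty$ almost everywhere
only if its integral is positive \cite{Kes}. As $DF$ is triangular, the two
exponents are the integrals of $\log|2x|$ and $\log|2y|$. The second one is
positive by (K3).
\end{proof}

\begin{proof}[Proof of the second conclusion]
Let $\phi$ be H\"older on $Y\times X$, and write $\phi_t=\phi(y_t,\cdot)$. Let
$K=\lfloor\sqrt n\rfloor$ and $t-s\geq K$. By Lemma~\ref{regular} and
\eqref{good}, $\int d_K(h_{s,t})\dd P\leq Cn^{-\gamma}$. So, on average over
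$y$, the function $\phi_th_{s,t}$ is within $Cn^{-\gamma}$ in $L^1$ of its
conditional expectation on $\cP_K$. Lemma~\ref{memory}, applied from time $t$,
yields
\begin{equation}\label{loss}
\int\Bigl\|\cL_{t,t+n}(\phi_th_{s,t})
-\Bigl(\int\phi_th_{s,t}\dd x\Bigr)h_{t,t+n}\Bigr\|_1\dd P
\leq C_\phi n^{-\gamma}.
\end{equation}
For $\phi=1$, this reads
\begin{equation}\label{loss1}
\int\|h_{s,t+n}-h_{t,t+n}\|_1\dd P\leq Cn^{-\gamma}.
\end{equation}
Thus $\|\mu_{t+n}-\mu_n\|\leq Cn^{-\gamma}$ in total variation for $t\geq K$.
So $\mu_n$ converges at this rate to an absolutely continuous invariant measure
$\mu$.

Let $\chi$ be bounded. Set $\bar\phi_j(y)=\int\phi\circ F^j(y,x)\dd x$, and
define $\bar\chi_l$ in the same way. Take $j=\lfloor\eta n\rfloor$ with
$\eta>0$ small, and $l=\lfloor n/2\rfloor$. For large $t$, we use \eqref{loss}
with $s=0$. We then use \eqref{loss1} to replace $h_{0,t}$ by $h_{t-j,t}$ and
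$h_{t,t+n}$ by $h_{t+n-l,t+n}$. This gives
\[
\int\phi\cdot\chi\circ F^n\dd\mu_t
=\int\bar\phi_j\cdot\bar\chi_l\circ g^{\,j+n-l}\dd P+O(n^{-\gamma}).
\]
The H\"older norm of $\bar\phi_j$ is $O(C^j)$. By (K5), the last integral equals
\[
\int\phi\dd\mu_j\int\chi\dd\mu_l+O(C^je^{-cn/2})
=\int\phi\dd\mu\int\chi\dd\mu+O(n^{-\gamma})
\]
if $\eta$ is small enough. Letting $t\to\infty$, we obtain the decay of
correlations. In particular $\mu$ is ergodic. It charges every atom of the
invariant $\sigma$-algebra, so there is only one atom.
\end{proof}

This proves Theorem~\ref{criterion} and, with Proposition~\ref{selection},
Theorem~\ref{main}.

\begin{thebibliography}{99}
\small

\bibitem{Ahl} L. Ahlfors, \emph{Conformal invariants}, McGraw-Hill, 1973.

\bibitem{Alv} J. F. Alves, SRB measures for non-hyperbolic systems with
multidimensional expansion, \emph{Ann. Sci. \'Ecole Norm. Sup.} 33 (2000).

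\bibitem{ABV} J. F. Alves, C. Bonatti, M. Viana, SRB measures for partially
hyperbolic systems whose central direction is mostly expanding,
\emph{Invent. Math.} 140 (2000).

\bibitem{ALP} J. F. Alves, S. Luzzatto, V. Pinheiro, Markov structures and
decay of correlations for non-uniformly expanding dynamical systems,
\emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 22 (2005).

\bibitem{AS} V. Ara\'ujo, J. Solano, Absolutely continuous invariant measures
for random non-uniformly expanding maps, arXiv:1111.4540.

\bibitem{AM} A. Avila, C. G. Moreira, Statistical properties of unimodal maps:
the quadratic family, \emph{Ann. of Math.} 161 (2005).

\bibitem{BC} M. Benedicks, L. Carleson, On iterations of $1-ax^2$ on $(-1,1)$,
\emph{Ann. of Math.} 122 (1985).

\bibitem{BLS} H. Bruin, S. Luzzatto, S. van Strien, Decay of correlations in
one-dimensional dynamics, \emph{Ann. Sci. \'Ecole Norm. Sup.} 36 (2003).

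\bibitem{BST} J. Buzzi, O. Sester, M. Tsujii, Weakly expanding skew-products of
quadratic maps, \emph{Ergodic Theory Dynam. Systems} 23 (2003).

\bibitem{CG} J.-R. Chazottes, S. Gou\"ezel, Optimal concentration inequalities
for dynamical systems, \emph{Comm. Math. Phys.} 316 (2012).

\bibitem{Gao} R. Gao, Viana maps driven by Benedicks--Carleson quadratic maps,
\emph{Trans. Amer. Math. Soc.} 374 (2021).

\bibitem{GS} R. Gao, W. Shen, Analytic skew-products of quadratic polynomials
over Misiurewicz--Thurston maps, arXiv:1207.2702.

\bibitem{GoS} M. Goldstein, W. Schlag, H\"older continuity of the integrated
density of states for quasi-periodic Schr\"odinger equations and averages of
shifts of subharmonic functions, \emph{Ann. of Math.} 154 (2001).

\bibitem{Gou} S. Gou\"ezel, Decay of correlations for nonuniformly expanding
systems, \emph{Bull. Soc. Math. France} 134 (2006).

\bibitem{GrS} J. Graczyk, S. Smirnov, Collet, Eckmann and H\"older,
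\emph{Invent. Math.} 133 (1998).

\bibitem{HS} W. Huang, W. Shen, Analytic skew products of quadratic polynomials
over circle expanding maps, arXiv:1209.2570.

\bibitem{Jak} M. Jakobson, Absolutely continuous invariant measures for
one-parameter families of one-dimensional maps, \emph{Comm. Math. Phys.} 81
(1981).

\bibitem{Kes} H. Kesten, Sums of stationary sequences cannot grow slower than
linearly, \emph{Proc. Amer. Math. Soc.} 49 (1975).

\bibitem{BLev} B. Ya. Levin, \emph{Lectures on entire functions}, Amer. Math.
Soc., 1996.

\bibitem{Lev} G. Levin, On an analytic approach to the Fatou conjecture,
\emph{Fund. Math.} 171 (2002).

\bibitem{Lyu} M. Lyubich, Almost every real quadratic map is either regular or
stochastic, \emph{Ann. of Math.} 156 (2002).

\bibitem{dMvS} W. de Melo, S. van Strien, \emph{One-dimensional dynamics},
Springer, 1993.

\bibitem{NvS} T. Nowicki, S. van Strien, Invariant measures exist under a
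summability condition for unimodal maps, \emph{Invent. Math.} 105 (1991).

\bibitem{PRS} F. Przytycki, J. Rivera-Letelier, S. Smirnov, Equivalence and
topological invariance of conditions for non-uniform hyperbolicity in the
iteration of rational maps, \emph{Invent. Math.} 151 (2003).

\bibitem{PR} F. Przytycki, S. Rohde, Porosity of Collet--Eckmann Julia sets,
\emph{Fund. Math.} 155 (1998).

\bibitem{Sch1} D. Schnellmann, Non-continuous weakly expanding skew-products of
quadratic maps with two positive Lyapunov exponents,
\emph{Ergodic Theory Dynam. Systems} 28 (2008).

\bibitem{Sch2} D. Schnellmann, Positive Lyapunov exponents for quadratic
skew-products over a Misiurewicz--Thurston map, \emph{Nonlinearity} 22 (2009).

\bibitem{Tsu} M. Tsujii, Positive Lyapunov exponents in families of one
dimensional dynamical systems, \emph{Invent. Math.} 111 (1993).

\bibitem{Via} M. Viana, Multidimensional nonhyperbolic attractors,
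\emph{Publ. Math. IH\'ES} 85 (1997).

\bibitem{You98} L.-S. Young, Statistical properties of dynamical systems with
some hyperbolicity, \emph{Ann. of Math.} 147 (1998).

\bibitem{You99} L.-S. Young, Recurrence times and rates of mixing,
\emph{Israel J. Math.} 110 (1999).

\end{thebibliography}

\end{document}
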